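\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\U}{\mathrm U}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\inv}{^{-1}}
\newcommand{\inner}[1]{\langle #1\rangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{maintheorem}{Theorem}

\title{Actions of mapping class groups below the dimension\\ of the abelian moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The mapping class group $\Gamma$ of a surface of genus $g$ acts on the abelian moduli space, a torus of dimension $2g$, preserving volume. We prove that, up to an additive constant, there is no smaller action of this kind: for an absolute constant $C_0$, every smooth measure preserving action of a finite index subgroup of $\Gamma$ on a closed connected manifold of dimension less than $2g-C_0$ has finite image. The same bound holds for linear representations. Both results follow from a vanishing theorem for non-abelian cocycles of $\Gamma$ over probability spaces.
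\end{abstract}

\section{Introduction}

Moduli spaces of flat connections are the main source of volume preserving actions of mapping class groups. Let $\Sigma$ be an oriented surface of genus $g$ which is closed, or has one puncture or one boundary component, and let $\Gamma$ be its mapping class group. The simplest example is the abelian moduli space
\[
\Hom(H_1(\Sigma),\U(1))\cong \U(1)^{2g},
\]
on which $\Gamma$ acts through $\mathrm{Sp}(2g,\Z)$. Andersen and Villemoes \cite{AV} showed that for $g\ge3$ the first cohomology of $\Gamma$ with coefficients in the smooth, or square integrable, functions on this torus vanishes. They relate this to Property~(T), and so to the question of how far $\Gamma$ shares the rigidity of lattices of higher rank.

For such a lattice, Zimmer's conjecture predicts the least dimension of a manifold on which it has an infinite volume preserving action. In this paper we determine that dimension for $\Gamma$ and all its finite index subgroups, up to an additive constant (see Theorem~\ref{thm:actions}).

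\begin{maintheorem}
There is an absolute constant $C_0$ with the following property. Let a finite index subgroup of $\Gamma$ act smoothly on a closed connected manifold $M$, preserving a Borel probability measure. If $\dim M<2g-C_0$, then the action has finite image.
\end{maintheorem}

The abelian moduli space shows that the coefficient $2$ is optimal. For lattices, results of this kind start from Zimmer's cocycle superrigidity theorem \cite{Zim}, which needs an ambient Lie group. Most of the paper is devoted to the following substitute (Theorem~\ref{thm:cocycle}).

\begin{maintheorem}
Let $\Gamma$ act on a standard probability space $X$, preserving the measure, and let $\alpha\colon\Gamma\times X\to\GL_n(\C)$ be a measurable cocycle with $\alpha(\varphi,\cdot)$ bounded for each $\varphi$. If $n<2g-C_0$, then $\alpha$ is cohomologous to a cocycle with values in $\U(n)$.
\end{maintheorem}

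To prove it, we build $\Sigma$ from a disc by attaching $2g$ bands, and follow the largest subbundle on which the mapping class group of the part already built preserves a metric. If $\alpha$ is not cohomologous to a unitary cocycle, this subbundle loses on average a dimension with each band. The estimates needed come from unitary representations, and rest on the next result (Theorem~\ref{thm:gap}). Its proof uses the theorem of Andersen and Villemoes on the value of a cocycle on a Dehn twist.

\begin{maintheorem}
For large $g$ the group $\Gamma$ has Property~(T). For a cyclic system of $3g$ Lickorish twists, the spectral gap of the unnormalized Laplacian is bounded below independently of $g$.
\end{maintheorem}

In large genus this contradicts the preprint \cite{And}, which is quoted in \cite{AV}. The recent literature treats the question as open \cite{Now}.

These results may be compared with the following earlier work. Brown, Fisher and Hurtado \cite{BFH} proved Zimmer's conjecture for a large class of lattices, using strong Property~(T), which $\Gamma$ does not have. Lee and Miller \cite{LM} recently completed the smooth volume preserving case by showing that, for Kazhdan groups, a measurable invariant metric can be replaced by a smooth one. We use their theorem in the last step. For mapping class groups, actions on the circle are studied in \cite{Par,BKK}, and actions on the sphere and the torus in \cite{FH}. Franks--Handel \cite{FH} and Korkmaz \cite{Kor} showed that representations of the full group $\Gamma$ of dimension less than $2g$ are trivial for $g\ge3$. Their arguments use relations between Dehn twists which are lost in subgroups of finite index.

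Two limitations should be stated. Our proof gives no value for $C_0$. The Prym torus of a double cover \cite{Loo} shows that $C_0\ge2$, and we do not know whether $C_0=2$ will do. Also, we do not treat actions without an invariant measure.

The paper is arranged as follows. Section~\ref{sec:motivation} gives a second motivation. Sections~\ref{sec:cohomology} and~\ref{sec:twists} collect facts about cocycles and about Dehn twists. In Section~\ref{sec:unitary} we prove the spectral gap and deduce estimates for vectors fixed by subsurface groups. Section~\ref{sec:bundles} applies these to bundles over probability spaces, and Section~\ref{sec:computation} contains the proofs of the main theorems.

\section{Motivation}\label{sec:motivation}

Apart from Zimmer's conjecture, a reason to study cocycles is that a representation of a finite index subgroup $\Gamma'$ gives a cocycle of $\Gamma$ over the finite set $\Gamma/\Gamma'$. Little is known about such representations. In dimension one, asking whether they have finite image is Ivanov's question on the virtual first Betti number; see \cite{Hol}. Landesman and Litt \cite{LL} proved finiteness on the point pushing subgroup in dimension less than $\sqrt{g+1}$. We obtain the following application.

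\begin{theorem}\label{thm:linear}
Every complex linear or projective representation of dimension less than $2g-C_0$ of a finite index subgroup of $\Gamma$ has finite image.
\end{theorem}

The proof is in Section~\ref{sec:applications}. The closed and punctured mapping class groups are quotients of the bordered one, so from now on $\Sigma$ has one boundary component. The letters $C$ and $\kappa$ denote large and small positive absolute constants, which may change from line to line.

\section{Group cohomology}\label{sec:cohomology}

We regard all Hilbert spaces as real. Let a group $G$ act on a Hilbert space $V$ by linear isometries. A cocycle is a map $u\colon G\to V$ with $u(st)=u(s)+su(t)$. It defines the affine action $s\cdot v=sv+u(s)$. Put
\[
\Phi(s)=u(s)+u(s\inv)=(1-s\inv)u(s).
\]
The gradient of $v\mapsto\|s\cdot v-v\|^2$ at $0$ is $-2\Phi(s)$. If $s$ and $t$ commute, then
\begin{equation}\label{eq:commute}
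(1-t)u(s)=(1-s)u(t),\qquad \inner{\Phi(s),u(t)}=\tfrac12\|(1-t)u(s)\|^2 ,
\end{equation}
and hence $\inner{\Phi(s),\Phi(t)}=\|(1-t)u(s)\|^2\ge0$.

Suppose that $G$ is an increasing union of groups $G_n$, and that $u_n$ are cocycles on $G_n$ with $\|u_n(s)\|$ bounded in $n$ for each $s$. Their ultralimit is a cocycle on $G$, and inner products between translates of its values are limits of those for the $u_n$. We use this several times. We also use Ekeland's principle \cite{Eke}.

\begin{lemma}\label{lem:ekeland}
Let $f\ge0$ be continuous on a complete metric space, let $p$ be a point and let $\varepsilon>0$. There is a point $q$ with $\varepsilon\, d(p,q)\le f(p)$ and $f(q')\ge f(q)-\varepsilon\, d(q,q')$ for all $q'$.
\end{lemma}

Now let a countable group $G$ act on a standard probability space $(X,\mu)$, preserving $\mu$. A \emph{bundle} is a measurable family $E=(E_x)$ of Hermitian spaces of bounded dimension, with measurable linear isomorphisms $E_x\to E_{sx}$ for $s\in G$. These are given up to scalars of modulus one and compose up to such scalars. For each $s$, their norms are required to be bounded in $x$. A bundle of rank $n$ is thus a bounded cocycle with values in $\GL_n(\C)/\U(1)$. Invariant subbundles and their quotients are again bundles; their rank may vary with $x$. A bundle is \emph{unitarizable} if it has an invariant measurable Hermitian metric, that is, if the cocycle is cohomologous to a unitary one. Null sets are ignored throughout.

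\section{Twists and relations}\label{sec:twists}

We use \cite{FM} for the braid and lantern relations, the Lickorish generators and the change of coordinates principle.

\subsection{Subsurfaces}

For a finite ordered set $A$, let $\Sigma_A$ be a disc with one-holed tori $T_i$, $i\in A$, glued in order along intervals of its boundary. Let $\Gamma_A$ be its mapping class group, and put $\Gamma_h=\Gamma_{[1,h]}$. An order preserving injection $A\to A'$ gives a canonical inclusion $\Gamma_A\to\Gamma_{A'}$, and for infinite $A$ we take the direct limit. Rotating the labels cyclically is an automorphism of $\Gamma_h$. If $A$ is an interval and $B$ is disjoint from $A$, then $\Gamma_A$ and $\Gamma_B$ commute. For any subsurface $S$ we write $\Gamma(S)$ for the group of mapping classes supported in $S$. Change of coordinates gives the following lemma.

\begin{lemma}\label{lem:move}
Let $A$ be a finite interval in an ordered set, and let $D,D'\subset A$ have the same size. There is $\sigma\in\Gamma_A$ such that, for every $B$ disjoint from $A$, conjugation by $\sigma$ is the canonical isomorphism $\Gamma_{B\cup D}\to\Gamma_{B\cup D'}$. If $D$ is an initial and $D'$ a final segment of $A$, then $\sigma$ also conjugates $\Gamma_{A\setminus D}$ to $\Gamma_{A\setminus D'}$.
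\end{lemma}

A \emph{band} in $T_i$ is a neighbourhood of a non-separating arc with both ends in the gluing interval. The group $\Gamma_{\{i\}}$ is transitive on bands. Up to isotopy, $T_i$ consists of two bands with alternating feet. Since $T_i$ cut along such an arc is an annulus, it also contains disjoint bands $N_i,N_i'$ with both feet of $N_i$ before both feet of $N_i'$.

Draw $\Sigma_{[1,h]}$ as a long rectangle with the tori on top, and let $J$ be its bottom side. Let $\hat a_i,\hat b_i$ be the cores of two alternating bands in $T_i$, extended down to $J$. Cutting along these arcs gives the usual polygon with sides $a_ib_ia_i\inv b_i\inv$. Let $\hat c_i$ be the diagonal cutting off $b_ia_i\inv b_i\inv a_{i+1}$. The arcs $\hat a_i,\hat b_i,\hat c_i$ are \emph{pairwise disjoint}, and closing them up along $J$ gives the Lickorish curves $a_i,b_i,c_i$, whose twists generate $\Gamma_h$. Put
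\[
S_i=\{\tau_{a_i},\tau_{b_i},\tau_{c_i}\}\subset\Gamma_{\{i,i+1\}}.
\]
By rotation, $S_i\subset\Gamma_h$ is defined for all $i\in\Z/h$. For $i<j$, let $x_{ij}\in\Gamma_{\{i,j\}}$ be the canonical image of $\tau_{c_1}\in\Gamma_2$. It is the twist in a band sum of $a_i$ and $a_j$.

\subsection{Slides}

Let $\hat\Sigma_B$ be $\Sigma_B$ with an annulus glued to the disc before all the tori. Let $c$ be the core of the annulus, let $e_k$ be the band sum of $c$ and $a_k$ across the disc, formed in the same way for all $k\in B$, and put $L=\Gamma_B$.

\begin{lemma}\label{lem:slides}
For a suitable choice of sign, the \emph{slides} $t_k=(\tau_{e_k}\tau_c\inv)^{\pm1}$ have the following properties.
\begin{enumerate}
\item[(a)] The pairs $(t_k,t_l)$ with $k<l$ are conjugate under $L$, as are the $t_k$. The slide $t_k$ commutes with $\tau_c$, and with $\Gamma_{B'}$ if $B'$ lies on one side of $k$.
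\item[(b)] For $k<l$ we have $t_kt_l=t\ell$, where $t$ is an $L$-conjugate of $t_k$ and $\ell\in L$ commutes with $t$.
\item[(c)] The group generated by $L$ and $t_k$ contains $\tau_c$.
\item[(d)] Let $\beta$ be an arc crossing the annulus next to its gluing interval. One of $t_k^{\pm1}$ takes $\beta$ to its band sum with $a_k$ through that interval.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from change of coordinates and disjointness. For (b), consider the lantern with boundary curves $c$, $a_k$, $a_l$ and the band sum $e$ of all three. Its interior curves are $e_k$, $e_l$ and a curve in $\Sigma_B$, and $e$ is in the $L$-orbit of $e_k$. The lantern relation gives (b) with the factors in one of the two orders, and inverting reverses the order. Part (c) follows from the braid relation between $\tau_{e_k}$ and $\tau_{b_k}$. For (d), the two twists insert into $\beta$ two turns around the annulus in opposite directions, one with a detour along $a_k$. For one of the signs the turns are adjacent and cancel.
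\end{proof}

\section{Unitary representations}\label{sec:unitary}

We begin by quoting the result of Andersen and Villemoes which we need.

\begin{theorem}[\cite{AV}]\label{thm:AV}
Let $u$ be a cocycle on $\Gamma_h$, $h\ge3$, with values in a Hilbert space. For every simple closed curve $c$, the vector $u(\tau_c)$ is orthogonal to all vectors fixed by $\tau_c$.
\end{theorem}

\subsection{Weak limits}

The idea that weak limits of generators are projections is taken from Sauer and Schesler \cite{SS}, who build on an argument of Nitsche for $\mathrm{Aut}(F_n)$. As they note, mapping class groups do not fit their framework, which needs an action of the symmetric group.

\begin{lemma}\label{lem:weak}
Let $B$ be $\N$ or $\Z$, and let $G=\langle L,t_1\rangle$ act by affine isometries on a Hilbert space. Let $p$ be fixed by $L$, and let $P$ be the projection onto the fixed set of $L$. As $k\to\infty$, the points $t_k^{\pm1}\cdot p$ converge weakly to $P(t_1^{\pm1}\cdot p)$, and this is the $G$-fixed point nearest to $p$.
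\end{lemma}
\begin{proof}
By Lemma~\ref{lem:slides}(a), the sequence $t_k\cdot p$ is bounded, its weak cluster points are fixed by $L$, and $Tp=P(t_k\cdot p)$ does not depend on $k$. So it converges weakly to $Tp$. By (b), $P(t_1t_k\cdot p)=Tp$, and letting $k\to\infty$ gives $T^2=T$.

Put $q=Tp$. Then $t_k\cdot q-q$ tends weakly to $0$, so
\[
\|t_1t_k\cdot q-q\|^2=\|t_k\cdot q-t_1\inv\cdot q\|^2\longrightarrow 2\|t_1\cdot q-q\|^2 .
\]
By (b), the left side equals $\|t_1\cdot q-q\|^2$. Hence $q$ is fixed by $G$. It lies in the closed convex hull of the orbit of $p$, so it is the nearest fixed point. With $q$ as origin, $T$ is an orthogonal projection. Taking adjoints gives the statement for $t_k\inv$.
\end{proof}

\begin{lemma}\label{lem:coherent}
Let $I$ consist of two consecutive copies of $\Z$, with groups $L_1,L_2\subset\Gamma_I$. Let $u$ be a cocycle on $\Gamma_I$ vanishing on $L_1$ and $L_2$, and let $P_r$ be the projection onto the vectors fixed by $L_r$. Let $x=x_{ij}$ and $x'=x_{i'j'}$, with $i<i'$ in the first copy and $j'<j$ in the second. Then
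\[
\|(1-x')u(x)\|=\|P_1P_2\Phi(x)\|\ge\kappa\|u(x)\|.
\]
\end{lemma}
\begin{proof}
The number $\inner{\Phi(x),\Phi(x')}$ does not depend on $i',j'$, by Lemma~\ref{lem:move}. As $i'\to\infty$ and $j'\to-\infty$, the vector $\Phi(x')$ tends weakly to $P_1P_2\Phi(x)$, as in the previous proof. With \eqref{eq:commute} this gives the equality. The left side passes to ultralimits, so for the inequality it suffices to show that $P_1P_2\Phi(x)=0$ implies $u(x)=0$.

Apply Lemma~\ref{lem:weak} to $L_2$ and the curve $a_i$. The point $w=P_2u(x^{\pm1})$ does not depend on $j$ and is fixed by $x$. Thus $u(x)=(1-x)w$ and $P_2xw=0$, whence $\|u(x)\|^2=2\|w\|^2$. Likewise $w_j=P_1u(x^{\pm1})$ satisfies $u(x)=(1-x)w_j$ and $\|u(x)\|^2=2\|w_j\|^2$. If $P_1P_2\Phi(x)=0$, then $P_1w=P_2w_j=0$, so $w\perp w_j$. Comparing norms gives $u(x)=w+w_j$, and hence $x^{\pm1}w=-w_j$.

Let $t_k=(x_{ik}\tau_{a_i}\inv)^{\pm1}$ be the slides, so that $t_k^{\pm1}w=-w_k$. Apply the relation $t_kt_l=t\ell$ and its inverse to $w$. This gives
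\[
t_kw_l=-tw=t_l\inv w_k ,
\]
and this vector is fixed by $L_1$. By Lemma~\ref{lem:weak} for $L_1$, the operators $P_1t_kP_1=P_1x_{ik}^{\pm1}P_1$ and $P_1t_l\inv P_1$ are orthogonal projections. They preserve the norms of $w_l$ and $w_k$ respectively, so $w_l=-tw=w_k$. But $w_l$ tends weakly to $P_2w_k=0$. Hence $w_k=0$ and $u(x)=0$.
\end{proof}

\subsection{Long twists}

For a cocycle $u$ on $\Gamma_\Z$, put $\mathcal E_l(u)=\sum_{s\in S_l}\|u(s)\|^2$.

\begin{lemma}\label{lem:long}
The following hold for all cocycles $u$ on $\Gamma_\Z$.
\begin{enumerate}
\item[(a)] For each $d\ge1$ there is $m>d$, independent of $u$, such that if all $\mathcal E_l(u)\le1$ and $j-i>2m$, then $\|u(x_{ij})\|\le m\bigl(1+\|(1-x_{i+d,j-d})u(x_{ij})\|\bigr)$.
\item[(b)] There is an absolute constant $m$ such that for all $i<j$,
\[
\|u(x_{ij})\|^2\le C(j-i)^{1/4}\sum_{l=i-m}^{j+m}\mathcal E_l(u).
\]
\end{enumerate}
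\end{lemma}
\begin{proof}
If (a) fails for every $m$, normalize $\|u(x_{ij})\|=1$ and take an ultralimit on growing neighbourhoods of $i$ and $j$. The result contradicts Lemma~\ref{lem:coherent}.

For (b), first let $I$ consist of $N+1$ consecutive copies of $\Z$, with groups $L_0,\dots,L_N$ and origins $i_0,\dots,i_N$. Let $u$ vanish on all $L_r$, and put $x_r=x_{i_{r-1}i_r}$. On the common fixed set of the $L_r$, consider $f(p)^2=\sum_r\|x_r\cdot p-p\|^2$. Taking $p$ as origin, the gradient of $f^2$ at $p$ is $-2\sum_rP_{r-1}P_r\Phi(x_r)$. The summands are weak limits of values of $\Phi$ on commuting twists, so their inner products are non-negative. By Lemma~\ref{lem:coherent}, $\|\nabla f\|\ge\kappa$ wherever $f>0$. By Lemma~\ref{lem:ekeland}, $f$ has a zero within distance $Cf(0)$ of $0$. This point is fixed by $\Gamma_I$. Hence
\[
\|u(x_{i_0i_N})\|^2\le K\sum_r\|u(x_r)\|^2,
\]
with $K$ independent of $N$.

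Fix $N$ with $4K(2/N)^{1/4}\le\frac12$. By another ultralimit there is $m$ such that, for all cocycles on $\Gamma_\Z$ and all $i_0<\dots<i_N$ with gaps larger than $2m+2$,
\[
\|u(x_{i_0i_N})\|^2\le 2K\sum_r\|u(x_{i_{r-1}i_r})\|^2+m\sum_r\sum_{|l-i_r|\le m}\mathcal E_l(u).
\]
Now induct on $j-i$. For bounded $j-i$ the claim holds with some $C\ge2m$. For large $j-i$, divide $[i,j]$ into $N$ nearly equal parts. Each $l$ lies within distance $m$ of at most two parts, so the coefficient of $\mathcal E_l(u)$ is at most $4KC(2(j-i)/N)^{1/4}+m\le C(j-i)^{1/4}$.
\end{proof}

\subsection{A uniform spectral gap}

\begin{theorem}\label{thm:gap}
There are $h_0$ and $\kappa>0$ such that for $h\ge h_0$, every unitary representation of $\Gamma_h$ and every vector $v$ orthogonal to the invariant vectors,
\[
\sum_{l\in\Z/h}\ \sum_{s\in S_l}\|v-sv\|^2\ge\kappa\|v\|^2 .
\]
In particular, $\Gamma_h$ has Property~(T).
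\end{theorem}

The comparison of bulk and boundary in the proof is modelled on Knabe's method for spin chains \cite{Kna}.

\begin{proof}
\emph{Step 1: a limiting cocycle.} Put $\Delta_l=\sum_{s\in S_l}(1-s)^*(1-s)$ and $\Delta=\sum_l\Delta_l$. If the theorem fails, then for a sequence $h\to\infty$ there are non-zero vectors $v$ in the spectral subspace of $\Delta$ for an interval $(0,\varepsilon_h]$, with $\varepsilon_h\to0$. Taking the direct sum over all rotations and scaling, we may assume that $\inner{\Delta_lv,v}=1$ for all $l$, and that $G_{lk}=\inner{\Delta_lv,\Delta_kv}$ is invariant under rotation. Then $\sum_kG_{lk}\le\varepsilon_h$ and $|G_{lk}|\le C$. Moreover $G_{lk}\ge0$ unless $l$ and $k$ are adjacent, since commuting positive operators have a positive product. For any real function $\chi$,
\[
\sum_{l,k}\chi_l\chi_kG_{lk}=\sum_l\chi_l^2\sum_kG_{lk}-\frac12\sum_{l,k}(\chi_l-\chi_k)^2G_{lk}
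\le\varepsilon_h\sum_l\chi_l^2+C\sum_l(\chi_{l+1}-\chi_l)^2 .
\]
The ultralimit of the coboundaries of the vectors $v$ is therefore a cocycle $u$ on $\Gamma_\Z$ with $\mathcal E_l(u)=1$ for all $l$ and
\begin{equation}\label{eq:harmonic}
\Bigl\|\sum_l\chi_l\sum_{s\in S_l}\Phi(s)\Bigr\|^2\le C\sum_l(\chi_{l+1}-\chi_l)^2
\end{equation}
for finitely supported $\chi$.

Suppose $\varphi$ commutes with $S_l$ for all $l$ within distance $r$ of a finite interval $I$. Take $\chi=1$ on $I$, falling linearly to $0$ over distance $r$. Pairing the sum in \eqref{eq:harmonic} with $u(\varphi)$ and using \eqref{eq:commute}, we get
\begin{equation}\label{eq:local}
\sum_{l\in I}\sum_{s\in S_l}\|(1-\varphi)u(s)\|^2=\sum_{l\in I}\sum_{s\in S_l}\|(1-s)u(\varphi)\|^2\le Cr^{-1/2}\|u(\varphi)\|.
\end{equation}

\emph{Step 2: the vectors $u(x_{ij})$ are bounded.} Let $m$ be as in Lemma~\ref{lem:long}(b), put $d=4m+4$, and let $y=u(x_{ij})$ with $j-i$ large. Cut $[i+d,j-d]$ at points $i+2^kd$ and $j-2^kd$. For each dyadic $r$ this gives a bounded number of pieces $[p,q]$ of length at most $Cr$ whose $m$-neighbourhoods have distance at least $r/C$ from $i$ and $j$. Apply Lemma~\ref{lem:long}(b) to the coboundary of $y$, and then \eqref{eq:local}. This gives
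\[
\|(1-x_{pq})y\|\le Cr^{1/8}r^{-1/4}\|y\|^{1/2},
\]
and the same bound holds for the twists in $T_p$ and $T_q$. By Lemma~\ref{lem:move}, $x_{i+d,j-d}$ is a product in which each group $\Gamma_{\{p,q\}}$ contributes two words of bounded length. Summing over $r$ gives $\|(1-x_{i+d,j-d})y\|\le C\|y\|^{1/2}$. By Lemma~\ref{lem:long}(a), $\|y\|\le C$.

It follows that, for each fixed element of some $\Gamma_k$, the cocycle $u$ is bounded on the set of all its canonical images in $\Gamma_\Z$.

\emph{Step 3: rerouting.} Fix a new integer $m$, and a much larger $R$. Let $W=\Sigma_{[1,3R]}$, and let $\mathcal C$ be the set of curves $a_l,b_l,c_l$ with $R\le l\le2R$. Thicken the arcs $\hat c$, $c\in\mathcal C$, to disjoint rectangles $N_c$. To one short side of each $N_c$, glue a surface $U_c$ of genus $m$ with one boundary component. The gluing is along $J$, so we may identify the result with a subsurface of $\Sigma_\Z$ in which the $U_c$ are blocks of $m$ consecutive tori with indices above $4R$.

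For $F\subset\mathcal C$, let $W_F$ be the union of $W$ and the $U_c$ with $c\in F$. For $c\notin F$, close $N_c$ up to an annulus by a strip running just outside $W_F$, along $J$ and around those $U_{c'}$, $c'\in F$, which lie in its way. This annulus together with $U_c$ is a copy of $\hat\Sigma_{[1,m]}$ meeting $W_F$ exactly in $N_c$. For $1\le k\le m$, let $t_{c,F,k}$ be the slide, or inverse slide, given by Lemma~\ref{lem:slides}(d). Up to isotopy, its restriction to $W_F$ is the identity off $N_c$, and reroutes $N_c$ inside $N_c\cup U_c$ through the $k$th torus of $U_c$. This rerouting does not depend on $F$.

Choose $k_c\in[1,m]$ independently and uniformly at random, and let $\iota$ be the embedding of $W$ obtained by rerouting all the $N_c$ accordingly. Any ordering $c^1,c^2,\dots$ of $\mathcal C$ gives a mapping class
\[
\cdots\, t_{c^2,\{c^1\},k_{c^2}}\; t_{c^1,\emptyset,k_{c^1}}
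\]
whose restriction to $W$ is $\iota$. Give the curves nine colours, according to their letter and to $l$ modulo $3$. For each colour $\nu$, let $\Psi_\nu$ be the mapping class for an ordering in which the curves of colour $\nu$ come first. Their slides have disjoint supports and are equal to $t_{c,k_c}:=t_{c,\emptyset,k_c}$. So for each $c$ of colour $\nu$,
\begin{equation}\label{eq:factor}
\Psi_\nu=\Psi^c\,t_{c,k_c},\qquad\text{with $\Psi^c$ independent of $k_c$.}
\end{equation}
Let $\Psi$ be one of the $\Psi_\nu$. Then $\theta_\nu=\Psi_\nu\inv\Psi$ fixes every curve in $W$.

For given $m$, the slides $t_{c,F,k}$ are canonical images of finitely many elements. The curve $\iota(c)$ runs through a bounded number of tori, and its twist is a canonical image of one of finitely many elements which do not depend on $m$. By Step~2,
\begin{equation}\label{eq:sizes}
\|u(\Psi)\|,\ \|u(\theta_\nu)\|\le C_mR,\qquad \|u(\tau_{\iota(c)})\|\le C .
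\end{equation}

\emph{Step 4: averaging over slides.} We claim that for every $\varepsilon>0$ there is $m$ such that, for large $R$ and all $c\in\mathcal C$,
\begin{equation}\label{eq:average}
\Bigl\|\frac1m\sum_{k=1}^m t_{c,k}\,u(\tau_c)\Bigr\|\le\varepsilon .
\end{equation}
Otherwise, restrict $u$ to the tori meeting $c$ together with $U_c$, and take an ultralimit first as $R\to\infty$ and then as $m\to\infty$. This is possible by Step~2. After the first limit, $y=u(\tau_c)$ is fixed by $\Gamma(U_c)$, by \eqref{eq:local}. So $\inner{t_{c,k}y,t_{c,l}y}$ has the same value for all $k<l$, and this value is at least $\varepsilon^2-1/m$. After the second limit, Lemma~\ref{lem:weak} shows that $t_{c,l}y$ tends weakly to the projection of $y$ onto a space of vectors fixed by $\tau_c$. This projection is zero by Theorem~\ref{thm:AV}, a contradiction.

\emph{Step 5: conclusion.} For $c\in\mathcal C$ and $s=\tau_c$, the identity $\Psi s\Psi\inv=\tau_{\iota(c)}$ gives
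\[
f_s:=\inner{\Psi u(s),u(\tau_{\iota(c)})}=\|u(s)\|^2-\inner{\Phi(s),u(\Psi\inv)} .
\]
Let $\chi$ be the tent function of height one on $[R,2R]$. By \eqref{eq:harmonic} and \eqref{eq:sizes},
\[
\sum_l\chi_l\sum_{s\in S_l}f_s\ge R/3-C_mR^{1/2}.
\]
On the other hand, if $c$ has colour $\nu$, then \eqref{eq:factor} gives
\[
f_s=\inner{t_{c,k_c}\theta_\nu u(s),(\Psi^c)\inv u(\tau_{\iota(c)})}.
\]
The second vector does not depend on $k_c$, since $\iota(c)=\Psi^c(c)$. By \eqref{eq:sizes} and \eqref{eq:average},
\[
|\Ex f_s|\le C\varepsilon+C\,\Ex\|(1-\theta_\nu)u(s)\| .
\]
By \eqref{eq:local}, \eqref{eq:sizes} and the Cauchy--Schwarz inequality, the last terms sum to at most $C_mR^{3/4}$. Hence $R/3\le C\varepsilon R+C_mR^{3/4}$. This is false for small $\varepsilon$ and large $R$.
\end{proof}

\subsection{Decay of correlations}

For $A\subset[1,h]$ and a unitary representation of $\Gamma_h$, let $P_A$ be the projection onto the vectors fixed by $\Gamma_A$, and put $P=P_{[1,h]}$. The next proof is the detectability lemma argument of \cite{AAV,KL}.

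\begin{proposition}\label{prop:decay}
Let $D\subset[1,h]$ be an interval and let $D'$ be disjoint from $D$. Put $j=h-|D|-|D'|$. Then $\|P_{D^c}P_{D'^c}-P\|\le Ce^{-\kappa j}$.
\end{proposition}
\begin{proof}
We may assume $h\ge h_0$ and $P=0$. By rotation and Lemma~\ref{lem:move}, we may assume that $D'$ is an interval opposite to $D$ on the circle $\Z/h$. For each generator $s$, put $m_s=1-\frac14(1-s)^*(1-s)$. Let $M$ be the product of all the $m_s$, with the twists in the $b_l$ coming last.

Let $y_t$ be the result of applying the first $t$ factors to a vector $y$, and put $\delta_t=\|y_{t-1}\|^2-\|y_t\|^2$. If the $t$th factor is $m_s$, then $\|(1-s)y_{t-1}\|^2\le4\delta_t$ and $\|y_t-y_{t-1}\|^2\le\delta_t$. Factors commuting with $s$ do not increase the displacement by $s$, and at most three factors fail to commute with $s$. Hence
\[
\sum_s\|(1-s)My\|^2\le C\sum_t\delta_t=C(\|y\|^2-\|My\|^2).
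\]
Theorem~\ref{thm:gap} now gives $\|M\|\le1-\kappa$.

Let $y$ be fixed by $\Gamma_{D^c}$ and $z$ by $\Gamma_{D'^c}$. During $r$ applications of $M$ to $y$, the vector stays fixed by all generators at distance more than $Cr$ from $D$. If $r\le j/C$, each factor therefore fixes either the current vector or $z$. So $\inner{y,z}=\inner{M^ry,z}$, which gives the estimate.
\end{proof}

Call two disjoint arcs in $\Sigma_{[1,h]}$ \emph{linked} if their ends alternate on the boundary. For an arc $\beta$, let $P_\beta$ be the projection onto the vectors fixed by the mapping class group of its complement.

\begin{lemma}\label{lem:linked}
If $\beta$ and $\beta'$ are linked, then $\|P_\beta P_{\beta'}-P\|\le Ce^{-\kappa h}$.
\end{lemma}
\begin{proof}
Assume $P=0$. By change of coordinates, the complement of $\beta'$ is $\hat\Sigma_B$ with $B=[2,h]$, and $\beta$ crosses its annulus. Let $y$ and $z$ be unit vectors in the ranges of $P_\beta$ and $P_{\beta'}$. Both are fixed by $\Gamma_B$. Put $T=P_Bt_2P_B$. Since $t_2$ fixes $z$, we have $|\inner{y,z}|\le\|Ty\|$.

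By Lemma~\ref{lem:slides}(b), $T=P_Bt_2t_hP_B$. The slide $t_2$ commutes with $\Gamma_{[3,h]}$ and $t_h$ with $\Gamma_{[2,h-1]}$. So Proposition~\ref{prop:decay} in $\Gamma_B$ gives $\|T^2-T\|\le\lambda:=Ce^{-\kappa h}$. For $w=Ty$ it follows that
\[
\|T^*w-w\|^2\le2\inner{w,w-Tw}\le2\lambda,
\]
and hence $\|w\|^2=\inner{T^*w,y}\le\inner{t_2y,y}+\sqrt{2\lambda}$.

By Lemma~\ref{lem:slides}(d), the arcs $\beta$ and $t_2(\beta)$ can be made disjoint, and their complement is then connected with three boundary components. After a change of coordinates they lie in two different tori $T_i$. Proposition~\ref{prop:decay} then gives $|\inner{t_2y,y}|\le\lambda$.
\end{proof}

The next result says that a vector which is uncorrelated with the result of moving many tori across a cut is almost uncorrelated with the result of moving a single band.

\begin{proposition}\label{prop:cut}
Let $A<B$ be adjacent intervals, each with at least $m$ elements, and let $j\le m/4$ be a power of $2$. Let $D$ and $D'$ consist of the last $j$ elements of $A$ and of $B$. Let $\sigma\in\Gamma_{D\cup B}$ move $D$ to $D'$ as in Lemma~\ref{lem:move}. Let $y,z$ be vectors of norm at most one in a unitary representation of $\Gamma_{A\cup B}$, such that
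\begin{enumerate}
\item[(i)] $y$ is fixed by $\Gamma_A$ and $\Gamma_B$, and $\inner{y,\sigma y}=0$;
\item[(ii)] $z$ is fixed by $\Gamma(\Sigma_B\cup N)$ for a band $N$ in the last torus of $A$, or by $\Gamma(\Sigma_A\cup N)$ for a band $N$ in the first torus of $B$.
\end{enumerate}
Then $|\inner{y,z}|\le Ce^{-\kappa m/j}$.
\end{proposition}
\begin{proof}
Write $\approx$ for equality up to $Ce^{-\kappa m}$. By Lemma~\ref{lem:move}, the vectors $y_F=P_{F\cup B}\,y$, for $F\subset A$ of a given size $i$, lie in one orbit of $\Gamma_A$. Let $q(i)$ be their squared norm. The vector $\sigma y$ is fixed by $\Gamma_{(D\cup B)\setminus D'}$, so Proposition~\ref{prop:decay} in $\Gamma_{D\cup B}$ gives $q(j)\approx\inner{y,\sigma y}=0$.

For $2i\le j$, let $F$ and $F'$ consist of the first and the last $i$ elements of $A$. Then $y_F$ is fixed by $\Gamma_{A\setminus F}$ and $y_{F'}$ by $\Gamma_{A\setminus F'}$. Proposition~\ref{prop:decay}, first in $\Gamma_{F\cup F'\cup B}$ and then in $\Gamma_A$, gives
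\begin{equation}\label{eq:double}
q(2i)\approx\inner{y_F,y_{F'}}\approx\|P_Ay_F\|^2\ge\inner{y_F,y}^2=q(i)^2 .
\end{equation}
By descending induction, $q(1)\le Ce^{-\kappa m/j}$.

Let $k$ be the last element of $A$. For a band $N$ in $T_k$, let $y_N$ be the projection of $y$ onto the vectors fixed by $\Gamma(\Sigma_B\cup N)$. These vectors lie in one orbit of $\Gamma_A$, and $y_N$ is fixed by the mapping classes of $\Sigma_A$ supported off the core of $N$. Take two bands $N,N'$ with alternating feet. Their co-cores are linked in $\Sigma_{\{k\}\cup B}$, and their cores, extended across the disc, are linked in $\Sigma_A$. So the computation \eqref{eq:double}, with Lemma~\ref{lem:linked} in place of Proposition~\ref{prop:decay}, gives
\[
q(1)\approx\inner{y_N,y_{N'}}\approx\|P_Ay_N\|^2\ge\|y_N\|^4 .
\]
This proves the first case of (ii).

For the second case, let $\sigma_1\in\Gamma_{\{k,k+1\}}$ move $k$ to $k+1$. Proposition~\ref{prop:decay} in $\Gamma_{\{k\}\cup B}$ and in $\Gamma_{A\cup\{k+1\}}$ gives
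\[
q(1)\approx\inner{y,\sigma_1\inv y}=\inner{y,\sigma_1y}\approx\|P_{A\cup\{k+1\}}y\|^2 .
\]
Now repeat the previous paragraph with $A$ and $B$ interchanged.
\end{proof}

\section{Bundles over probability spaces}\label{sec:bundles}

Let $E$ be a bundle for a group $H$. A sum of unitarizable subbundles is unitarizable, being a quotient of their direct sum. So there is a largest invariant unitarizable subbundle $K_H\subset E$. It is invariant under any ambient element normalizing $H$, and it shrinks when $H$ grows. We say that $H$ is \emph{tame} on $E$ at $x$ if $(K_H)_x=E_x$, and \emph{wild} otherwise. We write $K_A$ for $K_{\Gamma_A}$.

\subsection{Lyapunov exponents}

Let $\mathcal P_x$ be the symmetric space of Hermitian metrics on $E_x$, and let $\mathcal P$ be the resulting bundle over $X$. It carries an invariant measure, given by $\mu$ and the Riemannian volume of the fibres. For finitely generated $H$, we consider the Lyapunov exponents at $x$ of a lazy symmetric random walk on a finite generating set. The next lemma is known; see \cite[Chapter~9]{Zim} and \cite{Gui}.

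\begin{lemma}\label{lem:exponents}
Let $H$ have Property~(T). The exponents at $x$ sum to zero, and they all vanish if and only if $H$ is tame at $x$. If $H$ is wild everywhere, then $L^2(\mathcal P)$ has no non-zero invariant vector.
\end{lemma}
\begin{proof}
On an ergodic component, the integral of $\log|\det|$ is a homomorphism $H\to\mathbb R$, hence zero. This gives the sum. Where $H$ is tame, the exponents vanish by recurrence.

An invariant vector in $L^2(\mathcal P)$ gives an invariant family of finite measures on the fibres. A non-zero finite measure on $\mathcal P_x$ has a canonical centre: take the least integer radius for which some ball has more than half the mass, and take the circumcentre of the centres of all such balls. So $H$ is tame wherever the vector is non-zero.

Finally, restrict to an invariant set of positive measure on which the exponents vanish. Let $B_r\subset\mathcal P$ be the $r$-neighbourhood of the given metric, and let $Q$ be the Markov operator on $L^2(\mathcal P)$. For every $\varepsilon>0$, the numbers $\inner{Q^N1_{B_1},1_{B_{\varepsilon N}}}$ are bounded away from zero for large $N$, while the measure of $B_r$ grows at most exponentially in $r$. Hence $\|Q\|=1$, and Property~(T) gives a non-zero invariant vector.
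\end{proof}

For Kazhdan groups, tameness is therefore compatible with ergodic decomposition. Also, such a group is tame on an extension of bundles exactly where it is tame on both terms.

\subsection{Small subsurfaces}

The following estimate does not depend on the rank of $E$. Its proof is a version of the angle method of Garland and \.Zuk for non-positively curved targets; compare \cite{IN}. We use an energy of linear growth, so that exceptional sets do no harm.

\begin{proposition}\label{prop:wild}
If $\Gamma_h$ is wild everywhere and $k\le h$, then $\Gamma_k$ is tame on a set of measure at most $Ce^{-\kappa k}$.
\end{proposition}
\begin{proof}
It suffices to treat $k=h-\lfloor h/4\rfloor$, with $h$ large and $X$ ergodic. Indeed, let $p(k)$ be the measure in question. Applying that case to the wild ergodic components of $\Gamma_k$ gives $p(k-\lfloor k/4\rfloor)\le p(k)+Ce^{-\kappa k}$. The general case follows by summation, since $p$ is decreasing and $p(h)=0$.

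Let $A_0,A_1,A_2\subset[1,h]$ be disjoint intervals of length $\lfloor h/4\rfloor$, and put $G_i=\Gamma_{A_i^c}$. Let $X_i$ be the set where $G_i$ is tame. These sets have the same measure $p$. With $\lambda=Ce^{-\kappa h}$, two applications of Proposition~\ref{prop:decay} to $L^2(X)$ give
\begin{equation}\label{eq:triple}
\mu(X_0\cap X_1\cap X_2)\ge p^3-2\lambda .
\end{equation}
Choose a $G_i$-invariant metric over $X_i$. Its distance to the given metric changes by a bounded amount under each generator of $G_i$. Applying Theorem~\ref{thm:gap} to truncations shows that this distance is square integrable on almost every ergodic component of $G_i$. After removing from $X_i$ a $G_i$-invariant set of very small measure, we may assume that it is square integrable on $X_i$, and that \eqref{eq:triple} holds with $3\lambda$ in place of $2\lambda$.

Choose $\varepsilon>0$ so that unit balls in $\mathcal P_x$ whose centres are within distance $\varepsilon$ share half their volume. Triples $(\xi_0,\xi_1,\xi_2)$ of such invariant metrics form a complete space for the $L^2$ distance. On it, consider
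\[
f=\sum_{i<j}\int_{X_i\cap X_j}\sqrt{\varepsilon^2+d_{ij}^2}\;d\mu,\qquad d_{ij}=d(\xi_i,\xi_j).
\]
Put $v_{ij}=(\log_{\xi_i}\xi_j)/\sqrt{\varepsilon^2+d_{ij}^2}$ on $X_i\cap X_j$, and $v_{ij}=0$ elsewhere. This is a vector of norm at most one in the unitary representation of $G_i$ on square integrable vector fields along $\xi_i$, and it is fixed by $\Gamma_{(A_i\cup A_j)^c}$. Let $\Pi_i$ be the projection onto the $G_i$-invariant fields. For $\{i,j,l\}=\{0,1,2\}$, the gradient of $f$ with respect to $\xi_i$ is $-\Pi_i(v_{ij}+v_{il})$. By Lemma~\ref{lem:ekeland}, we may choose the triple so that these gradients have norm at most $\lambda$. Proposition~\ref{prop:decay} in $G_i$ then gives
\begin{equation}\label{eq:angles}
\inner{v_{ij},v_{il}}\le\inner{\Pi_iv_{ij},\Pi_iv_{il}}+\lambda\le2\lambda .
\end{equation}

We now bound the sum of the three integrands in \eqref{eq:angles} from below. It vanishes outside $X_0\cap X_1\cap X_2$. At a point of this set, let $a\ge b\ge c$ be the sides of the triangle $\xi_0\xi_1\xi_2$, let $\alpha\ge\beta\ge\gamma$ be the opposite angles of its Euclidean comparison triangle, and put $w_t=t/\sqrt{\varepsilon^2+t^2}$. Since $\mathcal P_x$ has non-positive curvature, the sum is at least
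\[
w_bw_c\cos\alpha+w_aw_c\cos\beta+w_aw_b\cos\gamma\ge\tfrac14w_a^2 .
\]
Here we used $\cos\beta\ge0$, $\cos\alpha+\cos\beta\ge0$, $\cos\gamma\ge\frac12$ and $b\ge a/2$. So the part of $X_0\cap X_1\cap X_2$ where $d_{01}\ge\varepsilon$ has measure at most $48\lambda$.

The normalized indicator functions of the unit balls around $\xi_0$ and $\xi_1$ are vectors in $L^2(\mathcal P)$ fixed by $G_0$ and $G_1$. By Lemma~\ref{lem:exponents} and Proposition~\ref{prop:decay}, their inner product is at most $\lambda$. So the set where $d_{01}<\varepsilon$ has measure at most $2\lambda$. Altogether, $p^3\le53\lambda$.
\end{proof}

\subsection{Commuting subgroups}

\begin{lemma}\label{lem:split}
There are $h_1\ge h_0$ and $\eta>0$ with the following property. Let $E$ be a bundle for $\Gamma_h\times H$, where $h\ge h_1$, and suppose that $\Gamma_h$ is wild on a set of positive measure. Then $E$ is a direct sum of $H$-invariant subbundles, at least $\eta h$ of which are non-zero on some common set of positive measure. In particular, $\dim E_x\ge\eta h$ wherever $\Gamma_h$ is wild.
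\end{lemma}
\begin{proof}
Choose $h_1$ so that the bound in Proposition~\ref{prop:wild} is at most $\frac12$ for $k=h_1$. Let $H_1,\dots,H_a$, with $a=\lfloor h/h_1\rfloor$, be the groups of disjoint intervals of length $h_1$. They are conjugate in $\Gamma_h$, so on a set of positive measure at least $a/2$ of them are wild.

Fix a typical two-sided trajectory of the random walk on $H_1$, and split $E$ into the Oseledets subspaces along it. Since $H_2,\dots,H_a$ and $H$ commute with $H_1$ and act with bounded norms, they preserve the summands. By Lemma~\ref{lem:exponents}, the splitting is non-trivial wherever $H_1$ is wild. Split each summand in the same way using $H_2$, and continue. Wherever $H_i$ is wild on $E$, it is wild on some summand, so the $i$th step increases the number of summands. For the last statement, apply this to each wild ergodic component.
\end{proof}

\begin{lemma}\label{lem:independent}
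Let $E$ be a bundle of rank $n$ for $\Gamma_g$. Let $A$ be an interval with $|A|\ge h_1$ and $\eta^2|A|(g-|A|)>n$, and let $B\subset A^c$ have at least $h_1$ elements. Wherever $\Gamma_B$ is wild,
\[
\dim K_A-\dim(K_A\cap K_B)\ge\eta|B| .
\]
\end{lemma}
\begin{proof}
Put $V=E/K_A$. By the remark after Lemma~\ref{lem:exponents}, $\Gamma_A$ is wild on any invariant subbundle of $V$ wherever that subbundle is non-zero. So by Lemma~\ref{lem:split}, such a subbundle has dimension at least $\eta|A|$ there. If $\Gamma_{A^c}$ were somewhere wild on $V$, the same lemma would give $\eta(g-|A|)$ independent subbundles of this kind, which is impossible. Hence $\Gamma_B$ is tame on $V$. It is also tame on $K_A\cap K_B$. Wherever it is wild on $E$, it is therefore wild on $K_A/(K_A\cap K_B)$, and Lemma~\ref{lem:split} applies once more.
\end{proof}

\section{Cohomology computation}\label{sec:computation}

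We can now prove the results stated in the introduction.

\subsection{Counting bands}

\begin{theorem}\label{thm:cocycle}
There is an absolute constant $C_1$ such that every bundle for $\Gamma_g$ of rank $n<2g-C_1$ is unitarizable.
\end{theorem}
\begin{proof}
Let $E$ be a bundle of rank $n\le2g$ which is not unitarizable. We must show that $n\ge2g-C_1$. We may assume that $g$ is large and that $\Gamma_g$ is wild everywhere.

Consider the increasing chain of subsurfaces
\[
W_{2k}=\Sigma_{[1,k]},\qquad W_{2k+1}=\Sigma_{[1,k]}\cup N_{k+1}.
\]
Put $K^i=K_{\Gamma(W_i)}$, and $d_i=\dim K^{i-1}-\dim K^i\ge0$ for $1\le i\le2g$. Then
\begin{equation}\label{eq:count}
n\ge\sum_i\Ex\, d_i=2g+\mathsf P-\mathsf Z,\qquad
\mathsf P=\sum_i\Ex\,(d_i-1)_+,\quad \mathsf Z=\sum_i\mu(d_i=0).
\end{equation}
We will show that $\mathsf Z\le\mathsf P+C$.

Let $\Omega$ be the set of pairs $(x,F)$, where $F\subset E_x$ is the fibre of a $\Gamma_g$-translate of some $K^i$. The fibres of $\Omega\to X$ are countable. Counting measure on the fibres and $\mu$ on $X$ give an invariant measure on $\Omega$, so $L^2(\Omega)$ is a unitary representation. Let $\delta_i$ be the indicator function of the graph of $K^i$. It is a unit vector, fixed by every element normalizing $\Gamma(W_i)$.

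Fix $k$ such that $m=\min(k,g-k)$ exceeds a large absolute constant. Put $\ell=\lfloor\sqrt m\rfloor$ and
\[
R=[1,\ell],\qquad A=[\ell+1,k],\qquad B=[k+1,g].
\]
Let $Y\subset X$ be the set where $\Gamma_R$ is wild and $\dim K_A-\dim K^{2k}\le10\ell$. It is invariant under $\Gamma_A$ and $\Gamma_B$, so $y=1_Y\delta_{2k}$ is fixed by both groups. Let $j$ be the least power of $2$ with $\eta j>10\ell$. Let $D$, $D'$ and $\sigma$ be as in Proposition~\ref{prop:cut}.

We claim that $\inner{y,\sigma y}=0$. The element $\sigma$ conjugates $\Gamma_{[1,k]}$ to a group containing $\Gamma_{R\cup D'}$. So if $\inner{y,\sigma y}\ne0$, then on a subset of $Y$ of positive measure we have
\[
K^{2k}\subset K_A\cap K_{R\cup D'} .
\]
On $Y$ the group $\Gamma_{R\cup D'}$ is wild, because $\Gamma_R$ is. Also $|A|(g-|A|)\ge mg/4$, so Lemma~\ref{lem:independent} applies. It gives $\dim K_A-\dim K^{2k}\ge\eta j>10\ell$ on that subset, contrary to the definition of $Y$. This proves the claim.

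The vector $\delta_{2k+1}$ is fixed by $\Gamma(\Sigma_A\cup N_{k+1})$. The vector $\delta_{2k-1}$ is fixed by $\Gamma(\Sigma_B\cup N_k')$, since $\Sigma_B\cup N'_k$ can be made disjoint from $W_{2k-1}$. As $j\le C\sqrt m$, Proposition~\ref{prop:cut} gives
\[
\mu\bigl(Y\cap\{K^{2k}=K^{2k\pm1}\}\bigr)=\inner{y,\delta_{2k\pm1}}\le Ce^{-\kappa\sqrt m}.
\]

It remains to estimate the complement of $Y$. By Proposition~\ref{prop:wild}, $\Gamma_R$ is tame on a set of measure at most $Ce^{-\kappa\ell}$. By Lemma~\ref{lem:move}, $\dim K_A-\dim K^{2k}$ has the same distribution as the sum of the $2\ell$ variables $d_i$ with $2k-2\ell<i\le2k$. If this sum exceeds $10\ell$, then the sum of the corresponding $(d_i-1)_+$ exceeds $8\ell$. By Markov's inequality,
\[
\mu(d_{2k}=0)+\mu(d_{2k+1}=0)\le Ce^{-\kappa\sqrt m}+\frac1{4\ell}\sum_{2k-2\ell<i\le2k}\Ex\,(d_i-1)_+ .
\]
Now sum over $k$. The first terms have a bounded sum, and only boundedly many values of $k$ were excluded. Fix $i$, and let $\ell^*$ be the largest value of $\ell$ among the $k$ for which $i$ occurs on the right. There are at most $\ell^*+1$ such $k$, and each has $\ell\ge\ell^*-1$. So the total coefficient of $\Ex(d_i-1)_+$ is at most one. Hence $\mathsf Z\le\mathsf P+C$, and \eqref{eq:count} gives $n\ge2g-C$.
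\end{proof}

\subsection{Representations and smooth actions}\label{sec:applications}

Take $C_0\ge\max(C_1+250,\,2h_0,\,12)$. The remaining statements are then vacuous unless $g\ge\max(h_0,6)$, in which case all finite index subgroups of $\Gamma$ have Property~(T).

We use the following theorem of Esnault and Groechenig \cite[Theorem~1.1]{EG}. On a smooth connected quasi-projective variety, an irreducible, cohomologically rigid complex local system with finite determinant and quasi-unipotent monodromy at infinity is defined over the ring of integers of a number field. Vanishing of the first cohomology with coefficients in the endomorphisms implies cohomological rigidity. The idea of combining this theorem with unitarity of the Galois conjugates is due to Landesman and Litt \cite{LL}.

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
We prove it for all dimensions $n<2g-C_1$, assuming $g\ge\max(h_0,6)$. Let $\Gamma'$ have finite index, and let $\rho\colon\Gamma'\to\PGL_n(\C)$ be a homomorphism. Lifting its values to matrices whose determinant has modulus one, and inducing, we get a bundle of rank $n$ over $\Gamma/\Gamma'$. By Theorem~\ref{thm:cocycle}, $\rho$ has relatively compact image. The same holds for the conjugate of $\rho$ by any automorphism of the field $\C$.

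The adjoint representation of $\rho$ is therefore unitary. By Property~(T), each irreducible summand has finite determinant and is cohomologically rigid. The group $\Gamma'$ is the fundamental group of a finite cover of the moduli space of curves with a non-zero tangent vector, which is smooth and quasi-projective. A power of each local monodromy at infinity is a product of commuting Dehn twists. Every Dehn twist is central in the mapping class group of a subsurface of genus at least $3$, which is perfect. So in any linear representation of $\Gamma$ it has determinant one on each of its generalized eigenspaces, and is quasi-unipotent. Applying this to induced representations shows that the monodromy at infinity is quasi-unipotent.

By \cite{EG}, each summand is defined over a ring of algebraic integers. All its Galois conjugates are bounded, so its image is finite. Hence $\rho$ has finite image. Finally, a linear representation with finite projective image is virtually scalar, and so has finite image by Property~(T).
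\end{proof}

\begin{theorem}\label{thm:actions}
Let a finite index subgroup $\Gamma'$ of $\Gamma$ act smoothly on a closed connected manifold $M$ of dimension $d<2g-C_0$, preserving a Borel probability measure. Then the action has finite image.
\end{theorem}
\begin{proof}
The complexified tangent bundle induces a bundle for $\Gamma$ of rank $d$ over $\Gamma\times_{\Gamma'}M$. By Theorem~\ref{thm:cocycle} it is unitarizable. Taking real parts, $\Gamma'$ preserves a measurable Riemannian metric.

Lee and Miller \cite[Theorem~1.4]{LM} prove that if a Kazhdan group acts smoothly on a closed connected manifold of dimension at least two, preserving a probability measure and a measurable Riemannian metric, then it preserves a smooth Riemannian metric. If $d=1$, we apply this to $M\times S^1$, with trivial action on the second factor. So the closure $G$ of the image of $\Gamma'$ is a compact Lie group of isometries, and $\dim G\le d'(d'+1)/2$, where $d'=\max(d,2)$.

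Passing to a subgroup of finite index, we may assume that $G$ is connected. It is semisimple by Property~(T). If it is non-trivial, then $\Gamma'$ maps densely to a simple compact Lie group $G_1$ of adjoint type with $\dim G_1\le\dim G$. A classical group whose defining complex representation has dimension $N$ has dimension at least $N(N-1)/2$. So $G_1$ embeds in $\PGL_N(\C)$ for some $N\le\max(d'+1,248)<2g-C_1$. This contradicts the preceding proof. Hence $G$ is trivial, and the original action has finite image.
\end{proof}

\end{document}
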